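\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bx}{\mathbf x}
\newcommand{\bj}{\mathbf j}
\newcommand{\Nm}{\mathbf N}
\newcommand{\Sbar}{\overline\Sigma}
\newcommand{\Salg}{\Sigma^{\mathrm{alg}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}

\title{Exact Interpolation and Waldspurger Formulas for Supersingular Rankin--Selberg $p$-adic $L$-functions}
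\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an eigenform of weight $k\ge2$, and let $p$ be inert or ramified in an imaginary quadratic field. We determine how the square roots of the central anticyclotomic Rankin--Selberg values of conductor prime to $p$ vary $p$-adically. After division by a power of a period and by an explicit quotient of factorials, they are exactly the values of a unique $p$-adic $L$-function. This function is locally analytic if $p$ is ramified or $a_p(f)=0$. Otherwise it has infinitely many simple poles, whose residues are explicit multiples of $a_p(f)$ times square roots of central values in the opposite critical range. For inert $p$ it also interpolates central values of conductor $p$. We prove a $p$-adic Waldspurger formula for it in every weight. The factorials cannot be omitted: a continuous function that interpolates these values up to a period, exactly or in the approximate sense of Kriz, is identically zero. The prime $p$ may be $2$, and a ramified $p$ may divide the level.
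\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Previous constructions}

Let $K$ be an imaginary quadratic field. When $p$ splits in $K$, the CM points attached to $K$ are ordinary. Serre--Tate coordinates then show that the Maass--Shimura derivatives $\delta^jf$ at these points depend analytically on $j$, once a period and an Euler factor are removed. This is the origin of the $p$-adic $L$-functions of Katz \cite{Ka}, Bertolini--Darmon--Prasanna \cite{BDP} and Liu--Zhang--Zhang \cite{LZZ}.

Kriz \cite{Kr} (see also the book \cite{Kr2}) took up non-split primes, with level and conductor prime to $p$. The main theorem of \cite{Kr} asserts that there is a continuous function with an ``approximate'' interpolation property: outside the range of interpolation, its square is the limit of the central values, normalized by a period. The theorem also contains a $p$-adic Waldspurger formula in weight two. An exact interpolation formula is stated there as an expectation.

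Andreatta and Iovita \cite{AI} obtained exact interpolation for characters whose conductor is divisible by a large enough power of $p$; for $p\ge5$ the power $p^2$ suffices. Their CM points lie near the ordinary locus. Fan and Wan \cite{FW} extend that method to Shimura curves, to $p=2$ and to principal series. For Hecke $L$-values of CM elliptic curves there are integral $p$-adic $L$-functions \cite{BKO,BKNO}, whose interpolation formulas contain a local period that varies with the character. Larson and Smith \cite{LS} showed that at non-split primes the CM values of $\delta^jf$ become highly divisible by $p$.

We return to the setting of \cite{Kr} and settle its interpolation problem. The expected formula fails, and we find the formula that holds in its place.

\subsection{Outline of the method}

The supersingular disc containing a CM point $x$ carries the Gross--Hopkins period map \cite{GH}. Write it as a meromorphic function $w$ whose zeros and poles correspond to the two eigenlines of the CM action. The numbers $\delta^jf(x)/j!$ are the Taylor coefficients of $f$ in the coordinate $w$, that is, the residues at $x$ of
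\[
f(w)\,w^{-j-1}\,dw .
\]
Expansions of this kind go back to Katz and Mori \cite{Mo} at ordinary points, and a de Rham period is also the coordinate used in \cite{Kr}. We make use of the poles of $w$ nearest to $x$.

If $p$ is ramified there is one such pole, a Galois conjugate of $x$, and $f$ is analytic on the $w$-line outside one or two small discs. Its Taylor coefficients are then locally analytic in $j$, by an argument of Amice and Fresnel \cite{AF}. If $p$ is inert there are $p+1$ such poles, the Hecke translates of a conjugate of $x$, and $w$ is essentially $U/(1-U^{p+1})$ for a coordinate $U$. The residue is then a sum of Beta integrals, which produce the factorials.

In both cases one function of $j$ computes three things: the residue at $x$ when $j\ge0$, the integral from $x$ to the poles when $-k<j<0$, and the residues at the poles when $j\le-k$. The second gives the Waldspurger formula. In the ramified case it resembles the formulas of Bertolini--Darmon \cite{BD} and Iovita--Spie\ss{} \cite{IS} on Mumford curves.

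\subsection{Main results}

Fix embeddings of $\overline\Q$ in $\C$ and $\C_p$, and normalize $v(p)=1$, $|p|=1/p$. Let $f\ne0$ be a holomorphic modular form of weight $k\ge2$, level $\Gamma_1(N)$ and nebentype $\epsilon$, with algebraic Fourier coefficients. We assume the Heegner hypothesis and fix an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\cong\Z/N\Z$. Let $p$ be any prime that does not split in $K$ and does not divide the conductor of $\epsilon$. Thus either $p\nmid N$, or $p$ is ramified and $p\,\|\,N$. If $p$ is inert we assume $T_pf=a_pf$.

Let $\cO_c$ be the order of conductor $c$, where $c$ is prime to $Np$. Let $\bx=(A,t,\omega)$ consist of an elliptic curve over $\overline\Q$ with CM by $\cO_c$, a generator $t$ of $A[\mathfrak N]$ and a non-zero differential. Whenever we divide such a triple by a subgroup, we take the image of $t$ and the differential that pulls back to $\omega$. We write $\fa\star\bx=\bx/A[\fa]$.

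Let $\mathcal I$ be the group of invertible $\cO_c$-ideals prime to $Ncp$. Fix a set $\cR\ni\cO_c$ of integral ideals in $\mathcal I$ representing $\Pic(\cO_c)$. Let $\Sigma$ be the set of characters $\chi$ of $\mathcal I$ such that, for some integer $j=j(\chi)$,
\begin{equation}\label{eq:char}
\chi(\alpha\cO_c)=\epsilon(\alpha\bmod\mathfrak N)\,\alpha^k(\alpha/\bar\alpha)^j
\qquad(\alpha\in\cO_c\text{ prime to }Ncp).
\end{equation}
These have infinity type $(k+j,-j)$. On the subset $\Sigma_+$ where $j\ge0$, put
\[
S(\chi)=\sum_{\fa\in\cR}\chi(\fa)^{-1}\Nm(\fa)^{-j}\,\delta^jf(\fa\star\bx)\in\overline\Q .
\]
Suppose that $f$ is a cuspidal newform, that $c$ and $d_K$ are odd and coprime, that $c$ divides the conductor of $\chi$, and that all finite local root numbers are $+1$. For $A=\C/\cO_c$ and $\omega=\Omega_\infty\,2\pi i\,dz$, Waldspurger's formula in the form of \cite[Theorems 5.4 and 5.5]{BDP} reads
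\begin{equation}\label{eq:BDP}
S(\chi)^2=\frac{C(f,\chi,c)}{w(f,\chi)\,\Omega_\infty^{2(k+2j)}}\,L(f,\chi^{-1},0),
\end{equation}
where $C(f,\chi,c)\neq0$ is explicit and $w(f,\chi)$ has complex modulus one. We prove everything for $S(\chi)$, so these extra conditions are needed only to pass to $L$-values.

For $j\ge0$ define
\[
\gamma(j)=\begin{cases}
j!&\text{if $p$ is ramified},\\[2pt]
(-1)^m\,j!\dbinom{j+k-1}{m},\quad m=\Big\lfloor\dfrac j{p+1}\Big\rfloor,&\text{if $p$ is inert.}
\end{cases}
\]
Let $\Sbar$ be the $p$-adic completion of $\Sigma_+$ (Section \ref{sec:char}). A \emph{quasi-meromorphic} function on $\Sbar$ is locally an analytic function plus a series of simple poles, located at points of $\Sigma$ with $j\le-k$, whose residues decay exponentially (Definition \ref{def:qm}). Finally, choose $\sigma\in\mathrm{Gal}(\overline\Q_p/\Q_p)$ non-trivial on $K$, in the inertia group if $p$ is ramified and a geometric Frobenius if $p$ is inert.

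\begin{theorem}[Theorems \ref{thm:interp}, \ref{thm:opposite}, \ref{thm:wald} and Corollaries \ref{cor:poles}, \ref{cor:two}]\label{thm:main}
There are a period $\Omega_p\in\C_p^\times$, independent of $f$, and a unique quasi-meromorphic function $\cL_p$ on $\Sbar$ such that
\begin{equation}\label{eq:interp}
\cL_p(\chi)=\Omega_p^{\,j}\,\frac{S(\chi)}{\gamma(j)}\qquad\text{for every }\chi\in\Sigma_+ .
\end{equation}
\begin{enumerate}
\item If $p$ is ramified or $a_p=0$, then $\cL_p$ is locally analytic. If $p$ is inert and $a_p\ne0$, then $\cL_p$ has infinitely many poles and is unbounded on $\Sigma_+$.
\item In the range $j\le-k$, the function $\cL_p$ interpolates the toric periods of conductor prime to $p$ if $p$ is ramified, and those of conductor $p$ if $p$ is inert. Its residues are explicit multiples of $a_p$ times the periods of conductor prime to $p$.
\item In the range $-k<j<0$ it satisfies a $p$-adic Waldspurger formula. In particular, let $f$ be cuspidal of weight $2$ and let $\chi=\Nm\chi_0\in\Sigma$ have $j=-1$. Let $P=\sum_{\fa\in\cR}\chi_0(\fa)^{-1}[\fa\star\bx-\infty]$ be the Heegner divisor, and let $P^\sigma$ be obtained by conjugating its points but not its coefficients. Then
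\begin{align*}
\cL_p(\chi)&=\Omega_p^{-1}\bigl(a_p\log_fP^\sigma-(p+1)\log_fP\bigr)&&\text{if $p$ is inert,}\\
\cL_p(\chi)=0,\qquad\frac{d\cL_p}{dj}(\chi)&=\Omega_p^{-1}\bigl(\log_fP-\log_fP^\sigma\bigr)&&\text{if $p$ is ramified.}
\end{align*}
\end{enumerate}
\end{theorem}

At each $\chi\in\Sigma$ that is not a pole, $\cL_p(\chi)$ is a limit of the numbers \eqref{eq:interp} along the weights $j+Mp^e$, for a fixed integer $M$ (Lemma \ref{lem:limit}). For example, let $f$ come from an elliptic curve $E/\Q$ of root number $w_E$ whose bad primes split in $K$. Take $p$ inert, $c=1$ and $\chi_0=1$. Then $\log_fP^\sigma=-w_E\log_fP$ by \cite[Proposition 5.3]{Gr}, so the limit is
\[
-\Omega_p^{-1}(p+1+w_Ea_p)\log_fP.
\]
It is non-zero exactly when the Heegner point on $E$ has infinite order.

Our second theorem shows that no choice of period can replace $\gamma(j)$.

\begin{theorem}\label{thm:nogo}
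Put $v_0=v(\Omega_p)-1/(p-1)$, and let $\lambda\in\C_p^\times$.
\begin{enumerate}
\item If $v(\lambda)>v_0$, then $\lambda^jS(\chi)\to0$ as $j\to+\infty$.
\item If $v(\lambda)\le v_0$, then $\lambda^jS$ is unbounded in every neighbourhood of every $\chi\in\Sigma_+$ with $S(\chi)\ne0$.
\end{enumerate}
Consequently, let $\Phi$ be continuous on $\Sbar$, and suppose that $\lambda^{2j}S(\chi)^2\to\Phi(\chi_\infty)$ whenever $\chi\in\Sigma_+$ tends to a point $\chi_\infty\notin\Sigma_+$. Then $\Phi=0$. The same holds for the subsets of $\Sigma_+$ defined by conditions on the conductor and the local root numbers, and for their closures.
\end{theorem}

This rules out exact interpolation with only a period and a continuous non-vanishing Euler factor. It also shows that a continuous function with the approximate interpolation property stated in \cite{Kr} is identically zero. We use no result of \cite{Kr}.

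We do not remove the Heegner hypothesis, and we do not treat a nebentype ramified at $p$. For $k>2$ our Waldspurger formula is expressed by integrals of $f$; we do not rewrite them as Abel--Jacobi images of cycles.

\section{Preliminaries for the construction}

We write $(y)_i=y(y+1)\cdots(y+i-1)$, and $|n|_\infty$ for the ordinary absolute value. Thus $|n|^{-1}\le|n|_\infty$ for a non-zero integer $n$. The letters $B>0$ and $0<\theta<1$ denote constants that may change from one use to the next.

\subsection{The space of characters}\label{sec:char}

Put $d=p+1$ if $p$ is inert, $d=2$ if $p\mid N$, and $d=1$ otherwise. Let $\cW=\varprojlim_e\Z/dp^e\Z$, and write $j\in\Z_p$ for the image of $\bj\in\cW$. For $\alpha$ prime to $p$, the number $\alpha/\bar\alpha$ is a $d$-th root of unity times a principal unit, so $(\alpha/\bar\alpha)^\bj$ is defined. Let $\Sbar$ be the set of pairs $(\chi,\bj)$ in which $\chi:\mathcal I\to\cO_{\C_p}^\times$ satisfies \eqref{eq:char} with exponent $\bj$. We drop $\bj$ from the notation. Each non-empty fibre of $\Sbar\to\cW$ is a torsor under the characters of $\Pic(\cO_c)$, and $\Sigma$ is the part above $\Z$.

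Let $h_c=\#\Pic(\cO_c)$ and $M=12\,d\,h_c\,p^{e_0}$. Define $\psi(\fa)=(\alpha/\bar\alpha)^{M/h_c}$, where $\fa^{h_c}=\alpha\cO_c$, and take $e_0$ so large that $\psi\equiv1\pmod{p^2}$. This is an unramified Hecke character of infinity type $(M,-M)$, trivial on the ramified primes. The sets $\{\chi\psi^s:s\in\Z_p\}$ form a finite partition of $\Sbar$, and $j$ maps each of them bijectively to a coset of $M\Z_p$. With $j$ as coordinate, $\Sbar$ is a compact $p$-adic manifold. The subset $\Sigma_+$ is dense, and $\chi\mapsto\chi(\fa)$ is locally analytic. If $p\nmid N$, the values $\chi(\alpha\cO_c)$ determine $\bj$ continuously, so $\Sbar$ is the closure of $\Sigma_+$ for uniform convergence, as in \cite{Kr}.

If $p$ is inert we write $\bj=(r,j)$, where $0\le r\le p$ is the class modulo $p+1$, and we put
\[
m=\frac{j-r}{p+1}\in\Z_p .
\]
Let $\Salg$ be the set of points with $j\in\Z$. For such a point,
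\begin{equation}\label{eq:condp}
\chi(\alpha\cO_c)=\epsilon(\alpha)\,\alpha^{k+j}\bar\alpha^{-j}\,[\alpha/\bar\alpha]^{r-j},
\end{equation}
where $[\,\cdot\,]$ is the Teichm\"uller representative. So $\chi$ is a Hecke character of infinity type $(k+j,-j)$. It lies in $\Sigma$ if $m\in\Z$, and otherwise the $p$-part of its conductor is $p$. If $p$ is ramified we put $\Salg=\Sigma$.

\subsection{Quasi-meromorphic functions}

\begin{definition}\label{def:qm}
A \emph{quasi-meromorphic function} on $\Sbar$ is given, on each sufficiently small disc $V$, by an expression
\[
\cL=\mathcal A(j)+\sum_{\chi^*}\frac{\rho(\chi^*)}{j-j^*},\qquad|\rho(\chi^*)|\le B\theta^{|j^*|_\infty}.
\]
Here $\mathcal A$ is a power series converging on $V$, and $\chi^*$ runs over the points of $V\cap\Sigma$ with $j^*=j(\chi^*)\le-k$. The \emph{poles} are the points at which the \emph{residue} $\rho$ is non-zero. We use the same terms on $\cW$, with $\Z$ in place of $\Sigma$.
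\end{definition}

The series converges at each point of $\Salg$ that is not a pole. A function without poles is locally analytic. Multiplication by a locally analytic function $g$ preserves the class and multiplies the residues by $g(\chi^*)$, because on a small disc the analytic functions $(g(j)-g(j^*))/(j-j^*)$ are bounded independently of $j^*$.

\begin{lemma}\label{lem:limit}
Let $\cL$ be quasi-meromorphic, let $\chi\in\Sigma$, and fix an integer $\ell\ge1$. Put $\chi_e=\chi\psi^{\ell p^e}$ and $j_e=j+\ell Mp^e$. Then $(j_e-j)\cL(\chi_e)\to\rho(\chi)$ as $e\to\infty$. If $\chi$ is not a pole, then $\cL(\chi_e)\to\cL(\chi)$. Moreover $\cL$ is determined by its values on $\Sigma_+$, and there it satisfies $|\cL|\le B(j+1)$.
\end{lemma}

\begin{proof}
Take $e$ so large that $j_e\ge0$, and let $j^*\ne j$ be the weight of a pole. If $|j-j^*|_\infty<p^e$, then $|j_e-j^*|=|j-j^*|$. Otherwise $|j_e-j^*|_\infty\le(\ell M+1)|j-j^*|_\infty$. In both cases $|j_e-j^*|^{-1}\le(\ell M+1)|j-j^*|_\infty$. So the series over $j^*\ne j$ converges uniformly in $e$, which gives both limits. Hence the values on $\Sigma_+$ determine the residues, and then they determine $\mathcal A$ by density. The bound follows from $|j-j^*|^{-1}\le j+|j^*|_\infty$ and compactness.
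\end{proof}

\subsection{The supersingular disc}

The reduction $\tilde A$ of $A$ is supersingular. Let $\cD$ be the generic fibre over $\C_p$ of its universal deformation space, and let $x\in\cD$ be the point given by $A$. The prime-to-$p$ part of $t$ extends uniquely over $\cD$. The de Rham cohomology of the universal curve is trivialized by its horizontal sections. So all its fibres are identified with one plane $H$, and the map on cohomology induced by an isogeny depends only on the reduction of the isogeny.

We use the following description of the Hodge line $\underline\omega\subset H\otimes\cO_\cD$, which comes from the Serre--Tate theorem and \cite[\S\S21--25]{GH}. Define $l_n\in\Q[u]$ by
\[
l_{-1}=0,\qquad l_0=1,\qquad p\,l_n=u^{p^{n-1}}l_{n-1}+l_{n-2}.
\]
The formal group with logarithm $\sum l_nX^{p^n}$ is a universal deformation in height two. An isomorphism of its special fibre with the formal group of $\tilde A$ identifies $\cD$ with the disc $v(u)>0$. Modulo $p$, the coordinate $u$ is the Hasse invariant up to a unit. In a suitable basis of $H$ the invariant differential has coordinates
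\[
\phi_0=\lim_n p^nl_{2n},\qquad\phi_1=\lim_n p^{n+1}l_{2n+1}.
\]
Put $\tau=\phi_1/\phi_0$.

\begin{lemma}\label{lem:phi}
The functions $\phi_0$ and $\phi_1/u$ are power series in $u^{p+1}$. If $\frac1{p(p+1)}<\nu\le\frac1{p+1}$, then on the disc $v(u)\ge\nu$ we have
\[
|\phi_1/u-1|<1,\qquad|\phi_0-1-u^{p+1}/p|<1 .
\]
In particular $\tau$ is an automorphism of the disc $v(u)>1/(p+1)$, and $|\tau|=|u|$ there.
\end{lemma}

\begin{proof}
Let $\phi_i^{(n)}$ be the $n$-th term of the sequence defining $\phi_i$. Then $\phi_1^{(0)}=u$ and $\phi_0^{(1)}=1+u^{p+1}/p$. For $n\ge1$,
\[
\phi_1^{(n)}-\phi_1^{(n-1)}=u^{p^{2n}}\phi_0^{(n)},\qquad
\phi_0^{(n+1)}-\phi_0^{(n)}=p^{-1}u^{p^{2n+1}}\phi_1^{(n)}.
\]
The first assertion follows. On the disc, induction gives $v(\phi_0^{(n)})\ge(p+1)\nu-1$ and $v(\phi_1^{(n)})\ge\nu$. Indeed, the first difference then has valuation at least $(p^2+p+1)\nu-1>\nu$, and the second has valuation at least $(p^3+1)\nu-1>0$. These bounds also give the stated inequalities.
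\end{proof}

For an integral ideal $\fa\in\mathcal I$, the group $A[\fa]$ extends to an \'etale subgroup of the universal curve. Evaluating $f$ on the quotient by this subgroup defines a section $f_\fa$ of $\underline\omega^k$. If $p\nmid N$, it is defined on all of $\cD$. If $p\mid N$, then $f$ also requires a subgroup of order $p$. We use the canonical subgroup, so that $f_\fa$ is defined on $v(u)<p/(p+1)$; see \cite[Theorem 3.3]{Bu}. Proposition \ref{prop:w} shows that at $x$ this is the subgroup determined by $t$.

\subsection{Maass--Shimura derivatives and the period coordinate}

An element $\alpha\in\cO_c$ acts on $\omega\in H$ by $\alpha$. Let $\eta\in H$ be the vector on which it acts by $\bar\alpha$, normalized by $\langle\omega,\eta\rangle=1$. The Hodge line is spanned by $\omega_w=\omega+w\eta$, for a meromorphic function $w$ on $\cD$. This function is a M\"obius transform of $\tau$, and $w(x)=0$. For a section $g$ of $\underline\omega^k$ we write $g=\tilde g\,\omega_w^k$. The function $\tilde g$ is analytic and vanishes to order at least $k$ at the poles of $w$.

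\begin{lemma}\label{lem:taylor}
The function $w$ is a local coordinate at $x$, and
\[
\frac{d^n\tilde f_\fa}{dw^n}(x)=\Nm(\fa)^{-n}\,\delta^nf(\fa\star\bx)\qquad(n\ge0).
\]
\end{lemma}

\begin{proof}
We have $\nabla\omega_w=\eta\,dw$. So the Kodaira--Spencer isomorphism sends $\omega_w^2$ to $\langle\omega_w,\nabla\omega_w\rangle=dw$, and $w$ is a local coordinate. Let $\tilde\nabla$ be $\nabla$ followed by the inverse of this isomorphism. The value $\delta^nf(\bx)$ is the coefficient of $\omega^{k+2n}$ in $(\tilde\nabla^nf)(x)$, with respect to the basis $\omega,\eta$ of CM eigenvectors \cite[\S1]{BDP}. As $\eta$ is horizontal,
\[
\tilde\nabla^n(\tilde f\omega_w^k)\equiv(d^n\tilde f/dw^n)\,\omega_w^{k+2n}\pmod\eta.
\]
This proves the formula for $\fa=\cO_c$. In general, the quotient isogeny pulls the normalized basis at $\fa\star\bx$ back to $(\omega,\Nm(\fa)\eta)$. Hence the period coordinate at $\fa\star\bx$ is $w/\Nm(\fa)$.
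\end{proof}

\subsection{The poles of the period coordinate}

If $p$ is ramified, then $A^\sigma$ has the same reduction as $A$. We put $\bx'=\bx^\sigma$, and let $x'\in\cD$ be the corresponding point.

If $p$ is inert, let $C\subset A^\sigma$ be one of the $p+1$ subgroups of order $p$. The isogeny $A^\sigma\to A^\sigma/C$ lifts the Frobenius $\tilde A^\sigma\to\tilde A$, which carries $t^\sigma$ to $t$. So $\bx^\sigma/C$ defines a point $x_C\in\cD$. We fix one $C$ and put $\bx'=\bx^\sigma/C$ and $x'=x_C$. This curve has CM by $\cO_{cp}$.

The endomorphism $\alpha^\sigma$ acts on $\omega^\sigma$ by $\bar\alpha$, and on the special fibre it corresponds to $\alpha$. Hence the Hodge line at $x'$ is spanned by $\eta$, and $x'$ is a pole of $w$. Write $\eta=\kappa\,\omega'$, where $\omega'$ is the differential of $\bx'$. In the inert case the same holds at each $x_C$, with the same $\kappa$, since all the isogenies have the same reduction.

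\begin{lemma}\label{lem:respole}
Let $j\le-k$ and put $j'=-j-k$. For an integral ideal $\fb\in\mathcal I$,
\[
\Res_{x'}\bigl(\tilde f_\fb\,w^{-j-1}dw\bigr)=\frac{(-1)^{j'+1}}{j'!}\,\kappa^{-k-2j'}\,\Nm(\fb)^{-j'}\,\delta^{j'}f(\bar\fb\star\bx').
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:taylor} at $x'$, with the basis $(\eta,-\omega)$. The period coordinate is $y=-1/w$, and $f_\fb$ is represented by $w^k\tilde f_\fb$. The subgroup lifting $\tilde A[\fb]$ is the kernel of $\bar\fb$ for the normalized CM action. Finally $\tilde f_\fb w^{-j-1}dw=(-1)^{j'+1}(w^k\tilde f_\fb)\,y^{-j'-1}dy$.
\end{proof}

\begin{proposition}\label{prop:w}
There is a constant $\Omega_p\in\C_p^\times$ with the following properties.
\begin{enumerate}
\item Let $p$ be inert. There is a disc $|U|\le R$ in $\cD$, with $R>1$, $U(x)=0$ and $U(x')=1$, on which
\[
w=\Omega_p\,\frac{U}{1-U^{p+1}}\,h(U),\qquad h\text{ analytic},\quad\sup|h-1|<1.
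\]
The points $x_C$ are the points $U=\zeta\in\mu_{p+1}$. Each $\alpha\in\cO_c$ prime to $p$ defines an automorphism of $\cD$ that fixes $x$, multiplies $w$ by $\alpha/\bar\alpha$, and sends $x'$ to $U=[\alpha/\bar\alpha]$.
\item Let $p$ be ramified, and put $\tau_0=\tau(x)$, $\tau_1=\tau(x')$. Then $v(u)=v(\tau)=1/2$ at both points, and
\[
w=\Omega_p\,\frac{\tau-\tau_0}{\tau-\tau_1}.
\]
The number $(\tau_0/\tau_1)^2$ is a principal unit. The canonical subgroup of $A$ is $A[\mathfrak p]$, where $\mathfrak p$ is the prime above $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The formal group of $A$ and the fibre at $u=0$ are both Lubin--Tate groups for $K_p$. So we may choose the isomorphism of special fibres so that $u(x)=0$. For $\zeta\in\mu_{p^2-1}$, the map $X\mapsto\zeta X$ is an isomorphism between the fibres at $\zeta^{p-1}u$ and $u$. Thus $\mu_{p^2-1}\subset\cO_{K_p}^\times$ acts on $\cD$ by rotations through $\mu_{p+1}$. By Lemma \ref{lem:phi} it acts on $\tau$ by the same rotations. Its eigenlines in $H$ are therefore $\tau=0$ and $\tau=\infty$, and $w$ is a constant multiple of $\tau$.

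Fix $\frac1{p(p+1)}<\nu<\frac1{p+1}$ in $\Q$. By Lemma \ref{lem:phi}, on $v(u)\ge\nu$ the function $\phi_1/u$ is a unit, and $\phi_0$ has exactly $p+1$ zeros, forming one orbit under $\mu_{p+1}$. The Hasse invariant of $A^\sigma$ vanishes modulo $p$, so $v(u(x_C))=1/(p+1)$ by \cite[Theorem 3.3]{Bu}. The $x_C$ are distinct, because an isogeny is determined by its reduction. Being poles of $w$, they are the zeros of $\phi_0$. With $U=u/u(x')$ we obtain the formula for $w$, with $h$ a unit. We choose $\Omega_p$ so that $h(0)=1$, and then $\sup|h-1|<1$.

The element $\alpha$ is an automorphism of the formal group of $\tilde A$, so it acts on $\cD$, fixing $x$. We normalize this action so that $\alpha^*w=(\alpha/\bar\alpha)w$. It is given by a series $(\alpha/\bar\alpha)u+\cdots$ with integral coefficients, and it permutes the poles of $w$. The last assertion follows.

(2) The formal group of $A$ is a Lubin--Tate group for the ramified field $K_p$. The non-zero points of $A[\mathfrak p]$ have valuation $\frac1{2(p-1)}$, and the other points of order $p$ have valuation $\frac1{2p(p-1)}$. So $A[\mathfrak p]$ is the canonical subgroup, and the Newton polygon of $[p]$ gives $v(u(x))=1/2$. The same holds for $x'$. As $1/2>1/(p+1)$, Lemma \ref{lem:phi} gives $v(\tau_i)=1/2$. The formula for $w$ holds because $w$ is a M\"obius transform of $\tau$ with its zero at $\tau_0$ and its pole at $\tau_1$.

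We have $\tau_1=\sigma\tau_0$. The conjugate of $x$ by $\sigma^2$ is a zero of $w$, so $\sigma\tau_1=\tau_0$. Hence $\sigma$ inverts the unit $\tau_0/\tau_1$. Since $\sigma$ acts trivially on the residue field, $(\tau_0/\tau_1)^2$ is a principal unit.
\end{proof}

\section{$p$-adic analysis of the Maass--Shimura derivatives}

Let $g$ be one of the sections $f_\fa$. For $j\in\Z$ put
\[
\xi_j(g)=\Omega_p^{\,j}\,\tilde g\,w^{-j-1}\,dw .
\]
This form is regular at $x$ for $j<0$, and regular at the poles of $w$ for $j>-k$. By Lemma \ref{lem:taylor},
\begin{equation}\label{eq:resx}
\Res_x\xi_j(f_\fa)=\frac{\Omega_p^{\,j}}{j!}\,\Nm(\fa)^{-j}\,\delta^jf(\fa\star\bx)\qquad(j\ge0).
\end{equation}
Integrals are taken term by term in the coordinate of a disc or an annulus. An annulus occurs only when $p\mid N$, and there $\int_x^{x'}d\tau/\tau$ is the logarithm of the unit $\tau_1/\tau_0$.

\subsection{The ramified case}

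\begin{proposition}\label{prop:ram}
Let $p$ be ramified. There is a locally analytic function $\Lambda_g$ on $\cW$ such that, for $j\in\Z$,
\[
\Lambda_g(j)=\begin{cases}\Res_x\xi_j(g)&j\ge0,\\0&-k<j<0,\\\Res_{x'}\xi_j(g)&j\le-k.\end{cases}
\]
For $-k<j<0$ we have $\Lambda_g'(j)=-\int_x^{x'}\xi_j(g)$.
\end{proposition}

\begin{proof}
Put $z=w/\Omega_p$ and $z_1=\tau_0/\tau_1$, so that $\xi_j(g)=\tilde g\,z^{-j-1}dz$. Choose rational numbers $\frac1{p+1}<\nu_1<\frac12<\nu_2<\frac p{p+1}$. We have
\[
z-1=\frac{\tau_1-\tau_0}{\tau-\tau_1},\qquad z-z_1=\frac{\tau(\tau_1-\tau_0)}{\tau_1(\tau-\tau_1)}.
\]
Hence the annulus $\nu_1\le v(\tau)\le\nu_2$ is the complement, in the projective $z$-line, of two open discs of radii less than $1$, centred at $1$ and $z_1$. The function $\tilde g$ is analytic on the annulus and vanishes at $z=\infty$. Its Mittag-Leffler expansion is
\[
\tilde g=\sum_{y\in\{1,z_1\}}\ \sum_{i\ge1}b_{y,i}\,(1-z/y)^{-i},\qquad|b_{y,i}|\le B\theta^i .
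\]
If $p\nmid N$, then $\tilde g$ extends across the second disc and $b_{z_1,i}=0$. Define
\[
\Lambda_g(\bj)=\sum_y y^{-\bj}\sum_{i\ge1}b_{y,i}\binom{j+i-1}{i-1}.
\]
If $p\mid N$, the power $z_1^{-\bj}$ is defined and locally analytic by Proposition \ref{prop:w}. On a disc of radius $p^{-e}$ about a point of $\Z_p$, the binomial polynomial has valuation at least $-\sum_{n>e}\lfloor(i-1)/p^n\rfloor\ge-i/p^e$. So the series is analytic on such discs for large $e$.

For $j\in\Z$, the form $(1-z/y)^{-i}z^{-j-1}dz$ has residue $-y^{-j}\binom{j+i-1}{i-1}$ at $y$. The residue theorem gives
\[
\Lambda_g(j)=\Res_{z=0}\xi_j(g)+\Res_{z=\infty}\xi_j(g),
\]
which proves the three formulas.

For the derivative, put $n=-j-1$. The function $z^n\tilde g$ has an expansion of the same kind and vanishes to order at least $2$ at $\infty$. The function attached to it is $\Lambda_g(\bj-n)$, since the two agree at all large integers. So we may assume that $j=-1$ and that $\tilde g$ has a double zero at $\infty$, which means $b_{1,1}+z_1b_{z_1,1}=0$. Then
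\[
\Lambda_g'(-1)=\sum_y\sum_{i\ge2}\frac{y\,b_{y,i}}{i-1}-z_1b_{z_1,1}\log z_1 .
\]
On the other hand, $\int_0^\infty(1-z/y)^{-i}dz=-y/(i-1)$ for $i\ge2$. The two terms with $i=1$ add up to
\[
z_1b_{z_1,1}\,d\log\frac{1-z}{1-z/z_1}=-z_1b_{z_1,1}\,\frac{d\tau}\tau,
\]
whose integral from $x$ to $x'$ is $z_1b_{z_1,1}\log z_1$.
\end{proof}

\subsection{The inert case}

By Proposition \ref{prop:w} there is an analytic function $G$ on $|U|\le R$, independent of $j$, with
\begin{equation}\label{eq:xi}
\xi_j(g)=G(U)\,h(U)^{-j}\,U^{-j-1}(1-U^{p+1})^{j+k-1}\,dU .
\end{equation}
Indeed $\tilde g$ is divisible by $(1-U^{p+1})^k$, and $(1-U^{p+1})^2dw$ is regular. Since $\sup|h-1|<1$, the power $h^{-j}$ is defined for $j\in\Z_p$. On small discs it is analytic in $j$ and has norm $1$. For $\bj=(r,j)$, let $b_i(\bj)$ be the coefficient of $U^{r+(p+1)i}$ in $Gh^{-j}$. On all sufficiently small discs in $\cW$, the $b_i$ are analytic and satisfy
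\[
|b_i|\le B\theta^i,\qquad\theta=R^{-p-1}.
\]
Define
\begin{equation}\label{eq:Lambda}
\Lambda_g(\bj)=\sum_{i\ge0}b_i(\bj)\,Q_i(m),\qquad Q_i(m)=\frac{(-m)_i}{(j+k-m)_i}=\frac{(-m)_i}{(pm+r+k)_i}.
\end{equation}

The poles of $Q_i$ in $|m|\le1$ are simple. They lie at integers $m$ for which $n=-(pm+r+k)$ satisfies $0\le n<i$. At such a point $j'=-j-k$ equals $n-m$, and $1\le-m\le j'$. There
\begin{equation}\label{eq:resQ}
\Res_mQ_i=\frac{(-1)^n(-m)_i}{p\,n!\,(i-1-n)!}
=\frac{(-1)^n\,j'!}{p\,n!\,(-m-1)!}\binom{i-m-1}{j'} .
\end{equation}
The last expression is also correct for $i\le n$, when it vanishes. It lies in $p^{-1}\Z$, because $n+(-m-1)<j'$.

\begin{lemma}\label{lem:ML}
The series \eqref{eq:Lambda} defines a quasi-meromorphic function on $\cW$, whose residues can be computed term by term. At each point with $j\in\Z$ where no $Q_i$ has a pole, the series converges to the value of this function.
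\end{lemma}

\begin{proof}
Fix $r$ and a disc $|m-m_0|\le p^{-e}$ with $m_0\in\Z_p$. Let $\|\cdot\|$ be its Gauss norm. For $a\in\Z$, the factors $m-a$ and $pm+a$ have Gauss valuations $\min(v(m_0-a),e)$ and $\min(v(pm_0+a),e+1)$. So the numerator of $Q_i$ has valuation at least $\sum_{s=1}^e\lfloor i/p^s\rfloor$, and its denominator has valuation at most $\sum_{s=1}^{e+1}\lceil i/p^s\rceil$. Hence
\[
\|Q_i\|\le p^{\,e+1+i/p^{e+1}} .
\]
Let $\mu$ run over the poles of $Q_i$ in the disc, and put
\[
\mathcal A_i=b_iQ_i-\sum_\mu\frac{b_i(\mu)\Res_\mu Q_i}{m-\mu}.
\]
This function is analytic on the disc. By \eqref{eq:resQ} each term of the sum has norm at most $B\theta^ip^{e+1}$. So $\|\mathcal A_i\|\le B\theta^ip^{\,e+1+i/p^{e+1}}$, and $\sum\mathcal A_i$ converges once $e$ is so large that $\theta p^{1/p^{e+1}}<1$.

The total residue $\sum_ib_i(\mu)\Res_\mu Q_i$ involves only the terms with $i>n=-(p\mu+r+k)$. It is therefore bounded by $pB\theta^n$, and $n$ grows linearly with $|j|_\infty$. Finally, if $j\in\Z$, then $(p+1)m\in\Z$, so $|m-\mu|^{-1}=O(i)$ for the poles $\mu\ne m$ of $Q_i$. The terms of the double series over $i$ and $\mu$ tend to zero, and we may interchange the sums.
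\end{proof}

\begin{proposition}\label{prop:inert}
Let $p$ be inert, and let $\bj=(r,j)$ with $j\in\Z$. In the sums below $\zeta$ runs over $\mu_{p+1}$.
\begin{enumerate}
\item If $j\ge0$ and $m\in\Z$, then $\Res_x\xi_j(g)=(-1)^m\binom{j+k-1}m\Lambda_g(\bj)$.
\item If $-k<j<0$, then
\[
\Lambda_g(\bj)=\frac{(-m)_{j+k}}{(j+k-1)!}\sum_\zeta\zeta^{j-r}\int_{U=0}^{U=\zeta}\xi_j(g).
\]
\item Let $j\le-k$ and $j'=-j-k$, and put $T=\sum_\zeta\zeta^{j-r}\Res_{U=\zeta}\xi_j(g)$. If $(m+1)_{j'}\ne0$, then $\bj$ is not a pole and $\Lambda_g(\bj)=-j'!\,T/(m+1)_{j'}$. If $(m+1)_{j'}=0$, the residue of $\Lambda_g$ at $\bj$ is
\[
\frac{p+1}p\cdot\frac{(-1)^{m+1}\,j'!}{(j'+m)!\,(-m-1)!}\,T .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:xi} the residue is $\sum_{i\le m}(-1)^{m-i}\binom{j+k-1}{m-i}b_i$. The coefficient of $b_i$ equals $(-1)^m\binom{j+k-1}mQ_i(m)$, and $Q_i(m)=0$ for $i>m$.

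In (2) and (3) the sum over $\zeta$ keeps exactly the monomials $U^{r+(p+1)i}$ of $Gh^{-j}$. Put $Z=U^{p+1}$. The $i$-th monomial contributes $b_i$ times the integral from $0$ to $1$, or the residue at $1$, of
\[
(p+1)\,U^{r+(p+1)i-j-1}(1-U^{p+1})^{j+k-1}dU=Z^{i-m-1}(1-Z)^{j+k-1}dZ .
\]

(2) The left side is a polynomial form in $U$, so its integral is a rational number and can be computed over $\mathbb R$. As $m<0$, it is the Beta integral
\[
\frac{(j+k-1)!}{(i-m)_{j+k}}=\frac{(j+k-1)!}{(-m)_{j+k}}\,Q_i(m).
\]

(3) The residues give
\[
T=(-1)^{j'+1}\sum_ib_i\binom{i-m-1}{j'}.
\]
The product $(m+1)_{j'}$ vanishes exactly when $m$ is an integer with $1\le-m\le j'$, which is the condition for some $Q_i$ to have a pole. If it does not vanish, then
\[
\binom{i-m-1}{j'}=\binom{-m-1}{j'}Q_i(m)=\frac{(-1)^{j'}(m+1)_{j'}}{j'!}\,Q_i(m),
\]
and the first formula follows. If it vanishes, sum \eqref{eq:resQ} against the $b_i$, with $n=j'+m$. This gives the residue in the variable $m$, and we multiply by $p+1$ to pass to the variable $j$.
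\end{proof}

\section{The $p$-adic $L$-function and $p$-adic Waldspurger formula}

\subsection{Construction and interpolation}

\begin{definition}
For $\chi\in\Sbar$ of weight $\bj$, put
\[
\cL_p(\chi)=\sum_{\fa\in\cR}\chi(\fa)^{-1}\Lambda_{f_\fa}(\bj).
\]
\end{definition}

\begin{theorem}\label{thm:interp}
The function $\cL_p$ is the unique quasi-meromorphic function satisfying \eqref{eq:interp}. It is locally analytic if $p$ is ramified.
\end{theorem}

\begin{proof}
The functions $\chi(\fa)^{-1}$ are locally analytic. So $\cL_p$ is locally analytic in the ramified case by Proposition \ref{prop:ram}, and quasi-meromorphic in the inert case by Lemma \ref{lem:ML}. Formula \eqref{eq:interp} follows from \eqref{eq:resx} and Propositions \ref{prop:ram} and \ref{prop:inert}(1). Uniqueness follows from Lemma \ref{lem:limit}.
\end{proof}

Put $\cR'=\cR$ if $p$ is ramified. If $p$ is inert, let $\cR'$ consist of the ideals $\alpha\fa$, where $\fa\in\cR$ and $\alpha$ runs over elements of $\cO_c$, prime to $Ncp$, representing $(\cO_c/p)^\times/\mathbb F_p^\times$. This list contains each class of $\Pic(\cO_{cp})$ exactly $\#\cO_c^\times/2$ times.

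\begin{lemma}\label{lem:orbit}
Let $p$ be inert and $\chi\in\Salg$. Then
\[
\sum_{\fb\in\cR'}\chi(\fb)^{-1}\Res_{x'}\xi_j(f_\fb)=\sum_{\fa\in\cR}\chi(\fa)^{-1}\sum_{\zeta}\zeta^{j-r}\Res_{U=\zeta}\xi_j(f_\fa).
\]
For $-k<j<0$ the same holds with $\int_x^{x'}$ and $\int_{U=0}^{U=\zeta}$ in place of the residues.
\end{lemma}

\begin{proof}
If $\fa\star\bx=(A_1,t_1,\omega_1)$, then $\alpha\fa\star\bx\cong(A_1,\alpha t_1,\alpha^{-1}\omega_1)$. By Lemma \ref{lem:taylor}, the analytic functions $\tilde f_{\alpha\fa}$ and $\epsilon(\alpha)\alpha^k\,\alpha^*\tilde f_\fa$ on $\cD$ have the same expansion at $x$, so they are equal. With \eqref{eq:condp} this gives
\[
\chi(\alpha\fa)^{-1}\xi_j(f_{\alpha\fa})=\chi(\fa)^{-1}\zeta^{j-r}\,\alpha^*\xi_j(f_\fa),\qquad\zeta=[\alpha/\bar\alpha].
\]
Now $\alpha$ fixes $x$ and sends $x'$ to $U=\zeta$, and $\zeta$ runs once through $\mu_{p+1}$.
\end{proof}

\subsection{The opposite critical range}

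Let $\chi\in\Salg$ with $j\le-k$, and put $j'=-j-k$. Define
\[
S'(\chi)=\sum_{\fb\in\cR'}\chi(\fb)^{-1}\Nm(\fb)^{-j'}\delta^{j'}f(\bar\fb\star\bx'),\qquad
\Xi(\chi)=(-1)^{j'}\Omega_p^{\,j}\,\kappa^{-k-2j'}S'(\chi).
\]
For $\chi\in\Sigma$, let $S^\sigma(\chi)$ be the same sum as $S'(\chi)$, with $\cR$ and $\bx^\sigma$ in place of $\cR'$ and $\bx'$. These are the toric periods of the character $\fa\mapsto\chi(\bar\fa)$, of infinity type $(k+j',-j')$, for the ideal $\overline{\mathfrak N}$. That character has the same $L$-function as $\chi$. So, under the hypotheses of \eqref{eq:BDP}, the square of $S^\sigma(\chi)$ is a non-zero multiple of $L(f,\chi^{-1},0)$. The same is true of $S'(\chi)$ when $p$ is ramified, or when $p$ is inert and $\chi\notin\Sigma$.

\begin{theorem}\label{thm:opposite}
Let $\chi\in\Salg$ with $j\le-k$.
\begin{enumerate}
\item If $p$ is ramified, then $\cL_p(\chi)=-\Xi(\chi)/j'!$.
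\item If $p$ is inert and $(m+1)_{j'}\ne0$, then $\cL_p(\chi)=\Xi(\chi)/(m+1)_{j'}$. This covers every $\chi$ that is ramified at $p$.
\item If $p$ is inert and $(m+1)_{j'}=0$, the residue of $\cL_p$ at $\chi$ is
\[
\frac{p+1}p\cdot\frac{(-1)^m\,\Xi(\chi)}{(j'+m)!\,(-m-1)!}.
\]
\end{enumerate}
If $p$ is inert and $\chi\in\Sigma$, then $S'(\chi)=p^{j'+1}a_p\,S^\sigma(\chi)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:respole},
\[
\sum_{\fb\in\cR'}\chi(\fb)^{-1}\Res_{x'}\xi_j(f_\fb)=-\Xi(\chi)/j'! .
\]
So (1) follows from Proposition \ref{prop:ram}, while (2) and (3) follow from Proposition \ref{prop:inert}(3) and Lemma \ref{lem:orbit}.

If $\chi\in\Sigma$, then $\zeta^{j-r}=1$. Lemma \ref{lem:orbit}, with Lemma \ref{lem:respole} applied at each $x_C$, gives
\[
S'(\chi)=\sum_{\fa\in\cR}\chi(\fa)^{-1}\Nm(\fa)^{-j'}\sum_C\delta^{j'}f\bigl((\bar\fa\star\bx^\sigma)/C\bigr).
\]
With our convention on differentials, the sum over $C$ is the operator $pT_p$. The last assertion follows from $T_p\delta^{j'}f=p^{j'}a_p\,\delta^{j'}f$.
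\end{proof}

\begin{corollary}\label{cor:poles}
Let $p$ be inert. If $a_p=0$, then $\cL_p$ is locally analytic. If $a_p\ne0$, then $\cL_p$ has infinitely many poles and is unbounded on $\Sigma_+$.
\end{corollary}

\begin{proof}
If $a_p=0$, all residues vanish by Theorem \ref{thm:opposite}. Suppose that $a_p\ne0$. Let $y$ be a point of the upper half-plane representing $\bx^\sigma$. Up to non-zero factors, the numbers $\delta^nf(\bx^\sigma)$ are the Taylor coefficients of $(1-X)^{-k}f\bigl(\frac{y-\bar yX}{1-X}\bigr)$; see \cite[\S5.1]{Za}. Infinitely many of them are non-zero. Otherwise $f$ would be a periodic rational function, hence constant, hence zero.

If $\delta^nf(\bx^\sigma)\ne0$, invariance under automorphisms gives $\epsilon(\alpha)\alpha^{-k-2n}=1$ for all $\alpha\in\cO_c^\times$. This is the condition for the fibre of $\Sigma$ above $j=-k-n$ to be non-empty. The sum of $S^\sigma(\chi)$ over that fibre is $h_c\,\delta^nf(\bx^\sigma)$, so some $S^\sigma(\chi)$ is non-zero. For large $n$ we have $1\le-m\le n$, and this $\chi$ is a pole. Unboundedness follows from Lemma \ref{lem:limit}.
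\end{proof}

\subsection{The $p$-adic Waldspurger formula}

Let $\chi\in\Salg$ with $-k<j<0$, and put
\[
J(\chi)=\Omega_p^{\,j}\sum_{\fb\in\cR'}\chi(\fb)^{-1}\int_x^{x'}\tilde f_\fb\,w^{-j-1}\,dw .
\]
Up to sign, $\tilde f\,w^n\,dw$ is the pairing of the vector-valued form $\tilde f\,\omega_w^{k-2}dw$ attached to $f$ with the horizontal section $\omega^n\eta^{k-2-n}$. Primitives of such pairings compute the Abel--Jacobi images of generalized Heegner cycles in \cite[\S3]{BDP}.

\begin{theorem}[$p$-adic Waldspurger formula]\label{thm:wald}
Let $\chi\in\Salg$ with $-k<j<0$. If $p$ is inert, then
\[
\cL_p(\chi)=\frac{(-m)_{j+k}}{(j+k-1)!}\,J(\chi).
\]
If $p$ is ramified, then $\cL_p(\chi)=0$ and $\frac{d\cL_p}{dj}(\chi)=-J(\chi)$.
\end{theorem}

\begin{proof}
The inert case follows from Proposition \ref{prop:inert}(2) and Lemma \ref{lem:orbit}. In the ramified case each $\Lambda_{f_\fa}$ vanishes at $j$. So the derivatives of the factors $\chi(\fa)^{-1}$ do not contribute, and Proposition \ref{prop:ram} gives the result.
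\end{proof}

Now let $f$ be cuspidal of weight $2$. Let $\log_f$ be the logarithm on the Jacobian of $X_1(N)$ attached to $\omega_f=f(q)\,dq/q$. It kills cuspidal divisors, by the Manin--Drinfeld theorem.

\begin{corollary}\label{cor:two}
The formulas of Theorem \ref{thm:main}(3) hold. If $p$ is inert, $j=-1$, and $\chi=\Nm\chi_0$ is ramified at $p$, then
\[
\cL_p(\chi)=\frac{r+1}{p+1}\,\Omega_p^{-1}\log_fP',\qquad P'=\sum_{\fb\in\cR'}\chi_0(\fb)^{-1}[\bar\fb\star\bx'-\infty].
\]
\end{corollary}

\begin{proof}
The period coordinate at $\fb\star\bx$ is $w/\Nm(\fb)$. So $\tilde f_\fb\,dw$ is $\Nm(\fb)$ times the pullback of $\omega_f$ under the map that divides by the lift of $\tilde A[\fb]$. This map sends $x$ to $\fb\star\bx$ and $x'$ to $\bar\fb\star\bx'$.

On a residue disc, the termwise integral of $\omega_f$ is given by $\log_f$. On an annulus the two differ by a constant times the difference of the valuations of the endpoints \cite[Proposition 3.29]{KRZ}. We apply this when $p\mid N$, after adding an auxiliary level if necessary so that the annulus embeds in the modular curve. The difference is zero, because $v(\tau_0)=v(\tau_1)$. Thus in all cases
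\[
J(\chi)=\Omega_p^{-1}\sum_{\fb\in\cR'}\chi_0(\fb)^{-1}\log_f[\bar\fb\star\bx'-\fb\star\bx].
\]
If $p$ is ramified, this is $\Omega_p^{-1}(\log_fP^\sigma-\log_fP)$.

If $p$ is inert and $\chi\in\Sigma$, then $m=-1$. By Lemma \ref{lem:orbit},
\[
\cL_p(\chi)=J(\chi)=\Omega_p^{-1}\sum_{\fa\in\cR}\chi_0(\fa)^{-1}\log_f\bigl[T_p(\fa\star\bx)^\sigma-(p+1)\,\fa\star\bx\bigr],
\]
and $\log_f\circ\,T_p=a_p\log_f$.

If $p$ is inert and $\chi\notin\Sigma$, then $-m=(r+1)/(p+1)$. The terms $\fb\star\bx$ cancel, since $\log_f[\alpha\fa\star\bx-\infty]=\epsilon(\alpha)\log_f[\fa\star\bx-\infty]$ and $\sum_\zeta\zeta^{-1-r}=0$.
\end{proof}

\subsection{The factorials cannot be removed}

\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Let $s(n)$ be the sum of the digits of $n$ in base $p$, so that $v(n!)=(n-s(n))/(p-1)$. By \eqref{eq:interp},
\[
v(\lambda^jS(\chi))=j\,v(\lambda/\Omega_p)+v(\gamma(j))+v(\cL_p(\chi)).
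\]
We have $v(\gamma(j))\ge v(j!)$, and $|\cL_p(\chi)|\le B(j+1)$ by Lemma \ref{lem:limit}. So the right side is at least $j(v(\lambda)-v_0)-O(\log j)$. This proves (1).

For (2), two of the numbers $1+p^2+\dots+p^{2i}$ are congruent modulo $M$. Their difference is a positive multiple $n$ of $M$ whose digits are $0$ or $1$, with no two $1$'s adjacent. By adding shifted copies of $n$ we can make $s(n)$ as large as we wish, keeping these properties. For such $n$ we have $s((p+1)n)=2s(n)$.

Put $\ell=(p+1)n/M$, and let $\chi_e=\chi\psi^{\ell p^e}$, of weight $j_e=j+(p+1)np^e$. For large $e$, passing from $j$ to $j_e$ increases the digit sums of $j$ and of $j+k-1$ by $2s(n)$. In the inert case it adds $np^e$ to $m$ and $np^{e+1}$ to $j+k-1-m$, and so increases each of their digit sums by $s(n)$. In both the ramified and the inert case we find
\[
v(\gamma(j_e))-v(\gamma(j))=\frac{j_e-j-2s(n)}{p-1}.
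\]
By Lemma \ref{lem:limit}, $\cL_p(\chi_e)\to\cL_p(\chi)\ne0$. Hence, for large $e$,
\[
v\bigl(\lambda^{j_e}S(\chi_e)\bigr)-v\bigl(\lambda^jS(\chi)\bigr)=(j_e-j)(v(\lambda)-v_0)-\frac{2s(n)}{p-1}\le-\frac{2s(n)}{p-1}.
\]
Since $\chi_e\to\chi$ and $s(n)$ is arbitrarily large, (2) follows.

Now let $\chi_\infty\notin\Sigma_+$. If $\chi\to\chi_\infty$ in $\Sigma_+$, then $j\to+\infty$, so $\Phi(\chi_\infty)=0$ in case (1). In case (2), suppose that $\Phi(\chi_\infty)\ne0$. Then $\lambda^jS$ is non-zero and bounded on the points of $\Sigma_+$ near $\chi_\infty$, which contradicts (2). So $\Phi$ vanishes outside the countable set $\Sigma_+$, and by continuity it vanishes everywhere.

The argument moves only along powers of $\psi$. Multiplication by $\psi$ changes neither the conductor nor the finite local root numbers. So the argument applies to the subsets named in the theorem.
\end{proof}

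\end{document}
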